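\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hmu}{\widehat{\mu}}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\numberwithin{equation}{section}

\begin{document}

\title[Two-sided Hardy inequality]{The two-sided Hardy inequality for all exponents greater than one}
\author{Claude}
\date{Autonomous unpublished manuscript}

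\begin{abstract}
Starting from the quadratic argument behind the Da Lio--Rivi\`ere--Wettstein inequality, we prove that for every $1<p<\infty$ the sum $\sum_{n\ge1}|\hmu(n)|^p/n$ is controlled by the norm of the measure $\mu$ and by the same sum over the negative frequencies. The quadratic argument alone gives this only for even integers $p$. The inequality fails for $p<1$. At $p=1$, which remains open, we prove it up to a power of $\log\log N$ for sums of length $N$. We also obtain a version for arbitrary open cones in $\R^d$.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is the method by which Da Lio, Rivi\`ere and Wettstein \cite{DRW}, and then Han, Qiu and Wang \cite{HQW}, obtained inequalities of Bourgain--Brezis type \cite{BB} on the circle. It rests on the fact that certain odd quadratic forms have bounded kernels, and are therefore bounded on $L^1$. In the simplest case, the uniform boundedness of $\sum_{n\le N}n^{-1}\sin 2\pi n(x-y)$ gives
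\begin{equation}\label{eq-quad}
\Big|\sum_{n=1}^N\frac{|\hmu(n)|^2-|\hmu(-n)|^2}{n}\Big|\le C\|\mu\|^2
\end{equation}
for every complex measure $\mu$ on $\T=\R/\Z$, where $\|\mu\|$ is the total variation.

In this paper we use this method on a different problem: for which $p$ does the \emph{two-sided Hardy inequality}
\begin{equation}\label{eq-Hp}
\sum_{n\ge1}\frac{|\hmu(n)|^p}{n}\le C_p\Big(\|\mu\|^p+\sum_{n\ge1}\frac{|\hmu(-n)|^p}{n}\Big)
\end{equation}
hold for all measures $\mu$ on $\T$?

The case $p=2$ follows from \eqref{eq-quad}. It goes back to Khrushchev and Peller, and the proof by \eqref{eq-quad} to Koosis and Pichorides; see \cite{HJ}. Convolution powers of $\mu$ then give all even integers $p$; see also \cite{Sa2}. The case $p=1$ would extend Hardy's inequality from $H^1$ to $L^1$. It has been asked in connection with the proof of Littlewood's conjecture \cite{MPS}; see \cite{Kl,Sa1}. Klemes \cite{Kl} proved the variant of it in which the means of $|\hmu|$ over the blocks $[4^{j-1},4^j)$ are replaced, on both sides, by quadratic means. To our knowledge, \eqref{eq-Hp} was not known for any $p$ other than an even integer. The difficulty is that $|\hmu|^p$ need not be the Fourier transform of a measure.

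\subsection{Main results}

\begin{theorem}\label{thm-circle}
The inequality \eqref{eq-Hp} holds for every $1<p<\infty$. It fails for every $0<p<1$.
\end{theorem}

We do not settle the remaining exponent $p=1$. For sums of length $N$, the estimate \eqref{eq-quad} and the Cauchy--Schwarz inequality give it with a loss of $(\log N)^{1/2}$. We reduce the loss as follows.

\begin{theorem}\label{thm-endpoint}
There is an absolute constant $C$ such that, for all measures $\mu$ on $\T$ and all $N\ge16$,
\[
\sum_{n=1}^N\frac{|\hmu(n)|}{n}\le C(\log\log N)^{16}\Big(\|\mu\|+\sum_{n=1}^N\frac{|\hmu(-n)|}{n}\Big).
\]
\end{theorem}

Let $h^1(\D)$ be the space of Poisson integrals of measures on $\T$. Let $F^p(\D)$ be the space of harmonic functions on the unit disk whose Fourier coefficients satisfy $\sum_{n\in\Z}|u_n|^p/(1+|n|)<\infty$. Then $F^2(\D)$ is the harmonic Bergman space, and the case $p=2$ of (i) below is the theorem of \cite{DRW}.

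\begin{corollary}\label{cor}
Let $1<p<\infty$ and $1/p+1/q=1$.
\begin{itemize}
\item[(i)] $(F^p(\D)+h^1(\D))\cap\Hol(\D)=F^p(\D)\cap\Hol(\D)$.
\item[(ii)] If $\sum_{n\ge1}n^{q-1}|c_n|^q<\infty$, then there is $f\in C(\T)$ such that $\widehat f(n)=c_n$ for all $n\ge1$ and $\sum_{n\in\Z}|n|^{q-1}|\widehat f(n)|^q<\infty$.
\end{itemize}
\end{corollary}

Part (ii) is a Bourgain--Brezis theorem for the critical Fourier--Lebesgue spaces. The recent results \cite{Ar1,Ar2,Dai} on the Bourgain--Brezis problem concern Sobolev, Besov and Triebel--Lizorkin norms, where the $L^p$ norm is taken in the space variable instead.

On $\R^d$, the negative half-line can be replaced by any open cone.

\begin{theorem}\label{thm-cone}
Let $1<p<\infty$ and let $\Omega\subset\R^d$ be a nonempty open cone with vertex at the origin. Then, for all finite complex measures $\mu$ on $\R^d$,
\[
\int_{\R^d}|\hmu(\xi)|^p\frac{d\xi}{|\xi|^d}\le C_{p,\Omega}\Big(\|\mu\|^p+\int_\Omega|\hmu(\xi)|^p\frac{d\xi}{|\xi|^d}\Big).
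\]
\end{theorem}

\subsection{Sketch of the proof}

For a ball $B$, write $\av{F}{B}=|B|^{-1}\int_BF$. All the inequalities above come from the next theorem. It says that, at most scales, $\hmu$ is about equally large in any two regions.

\begin{theorem}\label{thm-count}
Let $U,V$ be open balls in $\R^d$. There are $C,\eps_0>0$, depending only on $U$ and $V$, with the following property. Let $\|\mu\|\le1$, $1\le r\le2$ and $0<\eps<\eps_0$, and let $k$ be an integer with $2\le k\le\log(1/\eps)$. Then
\begin{equation}\label{eq-count}
\av{|\hmu|^r}{2^jU}^{1/r}\le Ck^2\Big(\av{|\hmu|^r}{2^jV}^{1/r}+\eps\Big)
\end{equation}
for all $j\in\Z$, with at most $C\eps^{-1-2/k}\log^{13}(1/\eps)$ exceptions.
\end{theorem}

The kernel in \eqref{eq-quad} is bounded because a pair of points $x,y$ contributes substantially at only a few dyadic scales, those with $n|x-y|\approx1$. We keep this mechanism, but replace $|x-y|$ by the distance from $x-y$ to a set of integer combinations of a finite set $T$. This gives a quadratic estimate for the \emph{local} quadratic means of $\hmu$ over translates of a Bohr set generated by $T$ (Proposition \ref{prop-quad}). The number of exceptional scales is roughly $|T|+\eps^{-1}$.

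It remains to choose $T$, independently of the scale, so that these local quadratic means are controlled by $L^r$ means. Approximating $\hmu$ itself by random sampling, as Croot and Sisask do in \cite{CS}, takes about $\eps^{-2}$ points and would only reach $p>2$. We show that about $\eps^{-1-2/k}$ random points are enough (Proposition \ref{prop-reg}). We group the points of the support into classes modulo $T$. If a class lies in many additive quadruples, further sampling doubles its mass, and this cannot happen often. On the other classes there are few quadruples, and a fourth moment computation gives a reverse H\"older inequality.

The observation that random sampling merges classes in the presence of many quadruples was used by Mande and Sanyal \cite{MS} for Boolean functions with sparse spectrum; see also \cite{San}. The fourth moment computation is in the manner of Rudin \cite{Ru}, and the use of nested Bohr sets in place of subgroups follows Bourgain \cite{Bo}.

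\section{Preliminaries on Bohr kernels}\label{sec-prelim}

We write $e(s)=e^{2\pi is}$. Let $T\subset\R^d$ be finite, $\lambda>0$ and $L\ge1$. For $n=(n_s)\in\Z^T$, put $|n|=\sum_s|n_s|$ and $nT=\sum_sn_ss$. Define
\[
\|z\|_{T,\lambda}:=\min_{n\in\Z^T}\big(|n|+\lambda|z-nT|\big),\qquad z\in\R^d.
\]
This function is even and subadditive, and it decreases when $T$ is enlarged. It is at most $1$ on $T$ and at most $\lambda|z|$ everywhere. Set
\[
\kappa(z):=\frac1Z\sum_{n\in\Z^T}\exp\Big(-\frac{|n|+\lambda|z-nT|}{L}\Big),
\]
where $Z\ge1$ is chosen so that $\kappa(0)=1$. Then $\kappa(z)=\int e(z\cdot u)w(u)\,du$ for an even probability density $w$. Indeed, $Zw$ is the product of a Poisson kernel of $\R^d$ and the periodic Poisson kernels $\sum_{l\in\Z}e^{-|l|/L}e(ls\cdot u)$, $s\in T$. For bounded $F$, define the local quadratic mean
\[
M_{T,L,\lambda}F:=(w*|F|^2)^{1/2}.
\]

\begin{lemma}\label{lem-kernel}
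For all $z\in\R^d$,
\begin{equation}\label{K1}
1-\kappa(z)\le\frac{\|z\|_{T,\lambda}}{L},\qquad 0<\kappa(z)\le(5L)^{|T|}\exp\Big(-\frac{\|z\|_{T,\lambda}}{2L}\Big).
\end{equation}
If $0\le F\le1$ and $B$ is a ball of radius at least $\lambda$, then $|\av{w*F}{B}-\av{F}{B}|\le C_dL^{-1/2}$.
\end{lemma}

\begin{proof}
Shifting the summation index by a minimizer for $\|z\|_{T,\lambda}$ gives $\kappa(z)\ge\exp(-\|z\|_{T,\lambda}/L)\kappa(0)$, which implies the first bound. For the second, note that $|n|+\lambda|z-nT|\ge(|n|+\|z\|_{T,\lambda})/2$ and $\sum_{l\in\Z}e^{-|l|/(2L)}\le5L$.

Finally, the difference of the two averages is at most $C_d\int\min(1,|u|/\lambda)w(u)\,du$. Moreover,
\[
\min(1,|u|/\lambda)^2\le C_d\,\av{1-\cos2\pi z\cdot u}{\{|z|<1/\lambda\}}.
\]
The integral of the right side against $w$ is at most $C_d/L$, by the first bound. The Cauchy--Schwarz inequality concludes the proof.
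\end{proof}

We now fix some notation for Sections \ref{sec-count}--\ref{sec-reg}. Let $\eps,k,r$ be as in Theorem \ref{thm-count}, with $\eps_0$ sufficiently small, and put
\[
Q:=\eps^{-8},\qquad t:=\eps^{-1-2/k}.
\]
Let $X=-X\subset\R^d$ be a set of $K$ points, where $\eps^{-5}\le K\le\eps^{-6}$, and let $|\theta_x|\le1$ for $x\in X$. For $A\subset X$, define the \emph{mass} $m(A):=|A|/K$ and
\[
S_A(v):=\frac1K\sum_{x\in A}\theta_xe(x\cdot v),\qquad S:=S_X.
\]
Thus $|S_A|\le m(A)$, and
\begin{equation}\label{eq-form}
(M_{T,L,\lambda}S_A)^2(v)=\frac1{K^2}\sum_{x,y\in A}\theta_x\overline{\theta_y}\,e((x-y)\cdot v)\,\kappa(x-y).
\end{equation}
We call $L$ \emph{admissible} if $Q\le L\le e^{1/\eps}$. For admissible $L$ and any $T\subset X$, Lemma \ref{lem-kernel} gives
\begin{gather}
\kappa(z)\le1/Q\quad\text{if }\|z\|_{T,\lambda}>QL,\label{K2}\\
|\av{w*F}{B}-\av{F}{B}|\le\eps^3\quad\text{if $0\le F\le1$ and $B$ has radius at least $\lambda$}.\label{K3}
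\end{gather}

\section{The Euclidean case}

\subsection{The derivation of Theorem \ref{thm-cone} from Theorem \ref{thm-count}}

Let $\|\mu\|\le1$ and $1<p\le2$. Take $r=p$, and denote the two means in \eqref{eq-count} by $a_j$ and $b_j$. Fix $k$ with $1+2/k<p$ and put $\gamma_j=(a_j-Ck^2b_j)_+\le1$. For all large integers $l$, Theorem \ref{thm-count} with $\eps=2^{-l}$ shows that
\[
\#\{j:\gamma_j>Ck^22^{-l}\}\le C2^{l(1+2/k)}l^{13}.
\]
Hence $\sum_j\gamma_j^p$ is bounded by a constant depending only on $p,U,V$. Consequently, for every $J\subset\Z$,
\begin{equation}\label{eq-blocks}
\sum_{j\in J}\av{|\hmu|^p}{2^jU}\le C_{p,U,V}\Big(1+\sum_{j\in J}\av{|\hmu|^p}{2^jV}\Big).
\end{equation}

Take $J=\Z$, $U=B(0,2)$, and a ball $V$ whose closure lies in $\Omega\setminus\{0\}$. The ball $2^jU$ contains the annulus $2^j\le|\xi|<2^{j+1}$, and the balls $2^jV$ have bounded overlap. So \eqref{eq-blocks} gives Theorem \ref{thm-cone} for $p\le2$. If $p>2$, put $l=\lceil p/2\rceil$ and apply the case $p/l\in(1,2]$ to the $l$-fold convolution power of $\mu$. \qed

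\subsection{The proof of Theorem \ref{thm-count}}\label{sec-count}

We need the following two propositions, stated in the notation of Section \ref{sec-prelim}.

\begin{proposition}\label{prop-quad}
Let $h_0\in\R^d$ and $T\subset X$, and let $L$ be admissible. For all but at most
\[
C(|T|+\eps^{-1}\log K)\log L
\]
integers $j$, there is $h\in2^jB(h_0,1)$ such that
\[
|M_{T,L,2^j}S(v+h)-M_{T,L,2^j}S(v)|\le C\eps,\qquad\forall v\in\R^d.
\]
The constant $C$ depends only on $|h_0|$.
\end{proposition}

\begin{proposition}\label{prop-reg}
There are an admissible $L$ with $\log L\le C\log^7(1/\eps)$ and a random set $T\subset X$ with $\E|T|\le Ct\log^6(1/\eps)$ such that, for every $\lambda>0$ and every ball $B$ of radius at least $\lambda$,
\[
\E\,\av{(M_{T,L,\lambda}S)^r}{B}\le(Ck^2)^r\big(\av{|S|^r}{B}+\eps^r\big).
\]
The constant $C$ is absolute.
\end{proposition}

Their proofs are given in Sections \ref{sec-quad} and \ref{sec-reg}.

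\begin{proof}[Proof of Theorem \ref{thm-count}]
We may assume $\|\mu\|=1$. Cover $U$ by finitely many balls whose radius is half that of $V$, and dilate $\mu$. This reduces us to the case $U=B(a,1)$, $V=B(b,2)$.

Let $J$ be any set of $\lceil C_0t\log^{13}(1/\eps)\rceil$ integers, where $C_0$ is a large constant. Since $t\le\eps^{-2}$, we have $|J|\le\eps^{-3}$. It suffices to prove that \eqref{eq-count} holds for at least one $j\in J$.

Write $d\mu=\theta\,d|\mu|$. Draw $K_0=\lceil2\eps^{-5}\rceil$ independent points $x_i$ with law $|\mu|$, and set $F(\xi)=K_0^{-1}\sum_i\theta(x_i)e(-x_i\cdot\xi)$. Then $\E|F(\xi)-\hmu(\xi)|^2\le1/K_0$ for all $\xi$. So for some choice of the points,
\[
\sum_{j\in J}\Big(\av{|F-\hmu|^2}{2^jU}+\av{|F-\hmu|^2}{2^jV}\Big)\le\frac{2|J|}{K_0}\le\eps^2.
\]
Move the points slightly, keeping the coefficients, so that the $2K_0$ points $\pm x_i$ are distinct and this sum is at most $4\eps^2$. Let $X$ be the set of these points. Then $F=2S$, with $S$ as in Section \ref{sec-prelim} and half of the $\theta_x$ equal to zero. It is therefore enough to prove \eqref{eq-count} for $S$ in place of $\hmu$.

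Take $L$ and $T$ from Proposition \ref{prop-reg}, and write $M_j=M_{T,L,2^j}$. Apply Proposition \ref{prop-quad} with $h_0=a-b$. The expected number of exceptional integers is at most $Ct\log^{13}(1/\eps)\le|J|/2$. Hence some $j\in J$ is nonexceptional with probability at least $1/2$.

On that event, $2^jU-h\subset2^jV$. By \eqref{K3}, Jensen's inequality and Proposition \ref{prop-quad},
\[
\av{|S|^r}{2^jU}\le\av{(M_jS)^r}{2^jU}+\eps^3\le C\big(\av{(M_jS)^r}{2^jV}+\eps^r\big).
\]
The left side is not random. We take expectations over this event and apply Proposition \ref{prop-reg}, which gives \eqref{eq-count}.
\end{proof}

\subsection{The proof of Proposition \ref{prop-quad}}\label{sec-quad}

Put $H=QL$ and
\[
D(z):=\dist\big(z,\{nT:|n|\le H\}\big).
\]
Let $\kappa_j$ and $M_j$ be the kernel and the mean associated with $(T,L,2^j)$. By \eqref{K2},
\begin{equation}\label{eq-far}
\kappa_j(z)\le1/Q\quad\text{if }D(z)>H2^{-j}.
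\end{equation}

For $x\in X$, let $\varrho(x)\ge0$ be the least number for which the set
\[
A_x=\{y\in X:D(x-y)\le\varrho(x)\}
\]
has mass at least $\eps$. Then
\begin{equation}\label{eq-small}
m\{y\in X:D(x-y)<\varrho(x)\}<\eps.
\end{equation}
There is a set $T'\subset X$ with $|T'|\le\eps^{-1}\log K+1$ which meets every $A_x$. Indeed, $l$ independent uniform points miss some $A_x$ with probability at most $Ke^{-\eps l}$. Consider the Bohr set
\[
\mathcal B:=\Big\{h\in\R^d:\dist(h\cdot s,\Z)\le\frac1{QH}\text{ for all }s\in T\cup T'\Big\}.
\]

\medskip
\noindent\textbf{Claim A.} The set $\mathcal B$ meets $2^jB(h_0,1)$ for all but at most $C|T\cup T'|\log L$ integers $j$.
\smallskip

Choose an integer $g\ge1$ with $|h_0|\sum_{l\ge1}2^{-gl}<1$. Suppose that $j_1<\dots<j_N$ are exceptional and congruent modulo $g$. For $I\subset\{1,\dots,N\}$, put $u_I=\sum_{i\in I}2^{j_i}h_0$. If $I\ne I'$ and $i$ is the largest element of their symmetric difference, then $u_I-u_{I'}\in\pm2^{j_i}B(h_0,1)$. Since $\mathcal B=-\mathcal B$, this difference is not in $\mathcal B$.

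Divide the torus $\T^{T\cup T'}$ into cubes of side $1/\lceil QH\rceil$. The $2^N$ points $(u_I\cdot s)_{s\in T\cup T'}$ then lie in different cubes, so $2^N\le\lceil QH\rceil^{|T\cup T'|}$. As $QH\le L^3$, the claim follows.

\medskip
Call a number $\varrho$ \emph{critical for $j$} if $2^{-j}/Q<\varrho\le H2^{-j}$. Each number is critical for at most $\ell:=\log_2(QH)+1$ integers $j$. This fact takes the place of the boundedness of the kernel in \eqref{eq-quad}. Define
\begin{align*}
Z_j&:=\{x\in X:\varrho(x)\text{ is critical for }j\},\\
W_j&:=\{(x,y)\in X^2:D(x-y)\text{ is critical for }j,\ D(x-y)<\max(\varrho(x),\varrho(y))\}.
\end{align*}
Using \eqref{eq-small} and the evenness of $D$, we get
\[
\sum_jm(Z_j)\le\ell,\qquad\sum_j\frac{|W_j|}{K^2}\le2\ell\eps.
\]
So for all but at most $3\ell/\eps$ integers $j$,
\begin{equation}\label{eq-good}
m(Z_j)\le\eps\quad\text{and}\quad|W_j|\le\eps^2K^2.
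\end{equation}
Fix $j$ satisfying \eqref{eq-good} for which there is $h\in\mathcal B\cap2^jB(h_0,1)$.

\medskip
\noindent\textbf{Claim B.} If $x,y\in X\setminus Z_j$ and $(x,y)\notin W_j$, then
\[
\kappa_j(x-y)\,|e(h\cdot(x-y))-1|\le C/Q.
\]

Since $h\in\mathcal B$, we have
\begin{equation}\label{eq-near}
|e(h\cdot z)-1|\le2\pi\big(Q^{-1}+|h|D(z)\big),\qquad\forall z\in\R^d.
\end{equation}
If $D(x-y)$ is not critical for $j$, the claim follows from \eqref{eq-far} or \eqref{eq-near}.

If it is critical, then $\varrho(x),\varrho(y)\le D(x-y)\le H2^{-j}$, because $(x,y)\notin W_j$. Neither $\varrho(x)$ nor $\varrho(y)$ is critical, so both are at most $2^{-j}/Q$. Pick $s\in T'\cap A_x$. By \eqref{eq-near} with $z=x-s$, and by the definition of $\mathcal B$, we get $|e(h\cdot x)-1|\le C/Q$. The same holds for $y$, which proves the claim.

\medskip
Let $S'=S_{X\setminus Z_j}$. By \eqref{eq-form}, \eqref{eq-good} and Claim B,
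\[
|(M_jS')^2(v+h)-(M_jS')^2(v)|\le2\eps^2+C/Q\le C\eps^2.
\]
Since $|M_jS-M_jS'|\le m(Z_j)\le\eps$ everywhere, the proposition follows. \qed

\subsection{The proof of Proposition \ref{prop-reg}}\label{sec-reg}

We use the following combinatorial fact, whose proof is deferred to the end of this section.

\begin{lemma}\label{lem-hit}
Let $0<\rho\le1$. Let $\mathcal E$ be a family of at least $\rho^{-2}$ ordered triples, each consisting of three distinct elements of a finite set. Assume that two different triples agree in at most one coordinate. Select the elements independently, each with probability at least $\rho$. Then, with probability at least $1/301$, some triple in $\mathcal E$ has two selected entries.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop-reg}]
Let $Y_1,Y_2,\dots$ be independent random subsets of $X$, each containing every point independently with probability $t/K$. A set $c\subset X$ meets $Y_i$ with probability at least
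\begin{equation}\label{eq-meet}
1-e^{-tm(c)}\ge\tfrac12\min(1,tm(c)).
\end{equation}
Put
\[
T_i=Y_1\cup\dots\cup Y_i,\qquad L_i=Q^{4i+1},\qquad 0\le i\le R+1.
\]
The integer $R\le C\log^6(1/\eps)$ is chosen below and does not depend on $\lambda$ or $B$. All these $L_i$ are admissible. We will take $T=T_R$ and $L=L_R$, which have the required sizes.

Fix $\lambda$ and $B$. Write $\|\cdot\|_i$, $\kappa_i$, $w_i$, $M_i$ for the objects associated with $(T_i,L_i,\lambda)$. Let $\cP_i$ be the partition of $X$ into the connected components of the graph which joins $x$ and $y$ when $\|x-y\|_i\le L_i/Q^2$. We call these components \emph{classes}. The partition $\cP_i$ refines $\cP_{i+1}$. If $c$ is a class, then so is $-c$, with the same mass. Since $K\le Q$ and $L_{i+1}=Q^4L_i$, we have
\begin{gather}
\|x-y\|_i\le L_i/Q\quad\text{if $x,y$ lie in the same class of $\cP_i$},\label{P1}\\
\text{$x,y$ lie in the same class of $\cP_{i+1}$}\quad\text{if }\|x-y\|_{i+1}\le Q^2L_i.\label{P2}
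\end{gather}
Choose a point $x_c$ in each $c\in\cP_i$ by some fixed rule. By \eqref{P1},
\begin{equation}\label{P3}
\|x_c\|_{i+1}\le1+L_i/Q\le L_i\quad\text{if $Y_{i+1}$ meets $c$}.
\end{equation}

Call $c\in\cP_i$ \emph{crowded} if there is a class $c'\ne c$ with $m(c')\ge m(c)$ and $\|x_c-x_{c'}\|_i\le2QL_i$. Two different uncrowded classes $c,c'$ then satisfy
\begin{equation}\label{P4}
\|x_c-x_{c'}\|_i>2QL_i.
\end{equation}
A \emph{relation} is an ordered quadruple $(c_1,c_2,c_3,c_4)$ of uncrowded classes with
\[
\|x_{c_1}+x_{c_2}-x_{c_3}-x_{c_4}\|_i\le QL_i.
\]
By \eqref{P4}, any three entries of a relation determine the fourth. A relation is \emph{proper} if no two of its entries are equal or opposite.

We say that $c\in\cP_i$ is \emph{unstable} if at least one of the following holds:
\begin{itemize}
\item[(a)] $c$ is crowded;
\item[(b)] $m(c)>1/t$, and some other class has mass at least $m(c)$;
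\item[(c)] $c$ is an entry of least mass in more than $16\min(1,tm(c))^{-2}$ proper relations.
\end{itemize}
Let $N_i$ be the union of the unstable classes of $\cP_i$. It depends only on $Y_1,\dots,Y_i$.

\medskip
\noindent\textbf{Claim I.} Condition on $Y_1,\dots,Y_i$ and let $c\in\cP_i$ be unstable. With probability at least $1/301$, the class of $\cP_{i+1}$ containing $c$ has mass at least $2m(c)$.
\smallskip

In case (a), this always happens, by \eqref{P2}. In case (b), $Y_{i+1}$ meets both classes with probability at least $1/4$, and then they merge by \eqref{P3} and \eqref{P2}.

In case (c), put $\rho=\frac12\min(1,tm(c))$. At least $\rho^{-2}$ of the relations in question have $c$ in the same position. Deleting $c$ from them leaves a family of triples as in Lemma \ref{lem-hit}. By \eqref{eq-meet}, the classes in these triples meet $Y_{i+1}$ independently, each with probability at least $\rho$. So, with probability at least $1/301$, the set $Y_{i+1}$ meets two entries of some triple. Let $c'$ be its third entry. By \eqref{P3}, for a suitable sign,
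\[
\|x_c\pm x_{c'}\|_{i+1}\le QL_i+2L_i\le Q^2L_i.
\]
Thus $c$ merges with $c'$ or with $-c'$. Both differ from $c$ and have mass at least $m(c)$. This proves Claim I.

\medskip
\noindent\textbf{Claim II.} There is an absolute constant $C_1\ge1$ such that, with $\Lambda=C_1k^2$,
\[
M_iS\le\Lambda\big(w_i*|S|+\eps+M_iS_{N_i}\big)\quad\text{on }\R^d.
\]

Fix $v\in\R^d$ and let $G=X\setminus N_i$. In this step, $c$ runs over the classes of $\cP_i$ which are not unstable, and $\|\cdot\|_{L^q}$ is taken with respect to $w_i(u)\,du$. Put
\[
\alpha_c=S_c(v),\qquad P(u)=\sum_c\alpha_ce(x_c\cdot u),\qquad\tau^2=\sum_c|\alpha_c|^2.
\]
Note that $|\alpha_c|\le m(c)$, so $\sum_c|\alpha_c|\le1$. By \eqref{P1} and \eqref{K1}, for $x\in c$,
\[
\|e(x\cdot u)-e(x_c\cdot u)\|_{L^2}^2=2-2\kappa_i(x-x_c)\le2/Q.
\]
Together with \eqref{P4} and \eqref{K2}, this gives
\begin{equation}\label{eq-P}
\|S_G(v+\cdot)-P\|_{L^2}\le\eps,\qquad\tau\le\|P\|_{L^2}+\eps.
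\end{equation}

We next estimate $\|P\|_{L^4}$. By (b), at most one of our classes has mass greater than $1/t$, and it contributes at most $\tau$. The classes with $|\alpha_c|\le\eps/K$ contribute at most $\eps$ in total. Put $\Gamma=\eps^{-1/k}$, so that $t=\Gamma^2/\eps$ and $\Gamma^{-6k}/t\le\eps/K$. The remaining classes can be divided into at most $6k$ families $\cF$, on each of which
\[
\beta<|\alpha_c|\le\Gamma\beta\quad\text{for some }\beta=\beta(\cF)\le1/t.
\]
Let $P_\cF$ be the corresponding part of $P$. Expanding the fourth power and using \eqref{K2}, we obtain
\[
\|P_\cF\|_{L^4}^4\le\frac1Q+\sum_{\text{relations in }\cF^4}|\alpha_{c_1}\alpha_{c_2}\alpha_{c_3}\alpha_{c_4}|.
\]

Consider first the relations which are not proper. There are $12$ ways to choose two positions and a sign $\pm$ linking the entries in them. Once these two entries are fixed, each of the other two determines the last one. Two applications of the Cauchy--Schwarz inequality therefore bound the contribution of these relations by $12\tau^4$.

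Every proper relation has an entry of least mass. All classes in $\cF$ have mass greater than $\beta$, and none satisfies (c). Hence there are at most $16|\cF|(t\beta)^{-2}$ proper relations in $\cF^4$. Since $|\cF|\beta^2\le\tau^2$, they contribute at most
\[
16|\cF|(t\beta)^{-2}(\Gamma\beta)^4\le16\,\Gamma^4t^{-2}\tau^2=16\,\eps^2\tau^2.
\]

Thus $\|P_\cF\|_{L^4}\le C(\tau+\eps)$. Summing over the families and using \eqref{eq-P}, we get
\[
\|P\|_{L^4}\le Ck(\|P\|_{L^2}+\eps).
\]
Now use $\|P\|_{L^2}\le\|P\|_{L^1}^{1/3}\|P\|_{L^4}^{2/3}$. Distinguishing whether or not $\|P\|_{L^2}\le\eps$, we find
\[
\|P\|_{L^2}\le Ck^2\|P\|_{L^1}+\eps.
\]
By \eqref{eq-P}, it follows that $M_iS_G\le Ck^2(w_i*|S_G|+\eps)$. Since $S=S_G+S_{N_i}$ and $w_i*|S_{N_i}|\le M_iS_{N_i}$, Claim II follows.

\medskip
For $A\subset X$, put $E_i(A):=\av{(M_iS_A)^r}{B}$.

\medskip
\noindent\textbf{Claim III.} If $i'\le i$, then $E_i(A)\le E_{i'}(A)+\eps^2$ for all $A\subset X$.
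\smallskip

Assume $i'<i$. We have $\kappa_{i'}(z)(1-\kappa_i(z))\le1/Q$ for all $z$. This follows from \eqref{K2} if $\|z\|_{i'}>QL_{i'}$, and from \eqref{K1} otherwise. Hence \eqref{eq-form} gives
\[
w_{i'}*(M_iS_A)^2\le(M_{i'}S_A)^2+1/Q.
\]
As $1\le r\le2$, Jensen's inequality yields $w_{i'}*(M_iS_A)^r\le(M_{i'}S_A)^r+Q^{-1/2}$. Average over $B$ and use \eqref{K3} to get the claim.

\medskip
We can now finish the proof. Set
\[
\Delta=\av{|S|^r}{B}+\eps^r,\qquad n=\lceil301(6\Lambda)^2\log_2K\rceil,\qquad R=n\lceil2\log_2(1/\eps)\rceil.
\]
Since $k\le\log(1/\eps)$, we do have $R\le C\log^6(1/\eps)$. Let $0\le i_0\le R-n$. By \eqref{K3} and Jensen's inequality, $\av{(w_i*|S|)^r}{B}\le\Delta$. Claims II and III then give
\begin{equation}\label{eq-window}
E_{i_0+n}(X)\le3\Lambda^r\big(4\Delta+E_{i_0}(N_i)\big),\qquad i_0<i\le i_0+n.
\end{equation}

If $A$ is a union of classes of $\cP_{i_0+1}$, then \eqref{P2}, \eqref{K2} and \eqref{eq-form} show that
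\begin{equation}\label{eq-orth}
\Big|(M_{i_0}S_A)^2-\sum_{c\in\cP_{i_0+1},\ c\subset A}(M_{i_0}S_c)^2\Big|\le\frac1Q.
\end{equation}
This applies to $A=X$ and to $A=N_i$ for $i>i_0$.

Let $\E'$ and $\PP'$ denote conditioning on $Y_1,\dots,Y_{i_0+1}$. The mass of the class containing a given point is nondecreasing in $i$ and lies in $[1/K,1]$. So it doubles at most $\log_2K$ times. By Claim I, for each $c\in\cP_{i_0+1}$,
\[
\frac1n\sum_{i=i_0+1}^{i_0+n}\PP'(c\subset N_i)\le\frac{301\log_2K}{n}\le(6\Lambda)^{-2}.
\]
Combining this with \eqref{eq-orth}, we get
\[
\frac1n\sum_{i=i_0+1}^{i_0+n}\E'(M_{i_0}S_{N_i})^2\le(6\Lambda)^{-2}(M_{i_0}S)^2+\frac2Q.
\]
By the concavity of $s\mapsto s^{r/2}$, it follows that
\[
\frac1n\sum_{i=i_0+1}^{i_0+n}\E'E_{i_0}(N_i)\le(6\Lambda)^{-r}E_{i_0}(X)+\eps^2.
\]
Averaging \eqref{eq-window} over $i$ and taking expectations, we arrive at
\[
\E E_{i_0+n}(X)\le15\Lambda^r\Delta+\tfrac12\E E_{i_0}(X).
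\]
Iterate this for $i_0=0,n,\dots,R-n$, starting from $E_0(X)\le1$. The result is
\[
\E E_R(X)\le30\Lambda^r\Delta+\eps^2,
\]
which proves the proposition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-hit}]
By monotonicity, we may assume that all selection probabilities equal $\rho$ and that $|\mathcal E|=N:=\lceil\rho^{-2}\rceil\le2\rho^{-2}$. Call an element \emph{heavy} if it lies in more than $8\sqrt N$ triples. There are at most $3\sqrt N/8$ heavy elements. Two coordinates determine a triple, so at most $3(3\sqrt N/8)^2\le N/2$ triples have two heavy entries.

From each of the other triples, choose a pair of entries which are not heavy. An unordered pair lies in at most $6$ triples. We therefore obtain a simple graph with at least $N/12$ edges and maximal degree at most $8\sqrt N\le12/\rho$.

Let $W$ be the number of its edges with both ends selected. Then $\E W\ge1/12$. Each edge is adjacent to at most $24/\rho$ others, so $\E W^2\le(\E W)^2+25\,\E W$. Hence
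\[
\PP(W>0)\ge\frac{(\E W)^2}{\E W^2}\ge\frac{\E W}{\E W+25}\ge\frac1{301}.\qedhere
\]
\end{proof}

\section{The circle case}

Let $\mu$ be a measure on $\T$ with $\|\mu\|\le1$. Extend it periodically to $\R$ and multiply it by $(\sin\pi x/\pi x)^2$. The resulting measure $\nu$ satisfies
\[
\|\nu\|=\|\mu\|,\qquad\widehat\nu(\xi)=\sum_{n\in\Z}\hmu(n)(1-|\xi-n|)_+.
\]
For $1\le r\le2$, the integral $\int_n^{n+1}|\widehat\nu|^r$ is thus comparable to $|\hmu(n)|^r+|\hmu(n+1)|^r$. Take $U=(1,2)$ and $V=(-2,-1)$. Then, with absolute constants and for all $M\ge1$,
\begin{equation}\label{eq-transfer}
\sum_{j=0}^{M-1}\av{|\widehat\nu|^r}{2^jU}\asymp\sum_{n=1}^{2^M}\frac{|\hmu(n)|^r}{n},\qquad
\sum_{j=0}^{M-1}\av{|\widehat\nu|^r}{2^jV}\asymp\sum_{n=1}^{2^M}\frac{|\hmu(-n)|^r}{n}.
\end{equation}

\subsection{The proof of Theorem \ref{thm-circle}}

For $1<p\le2$, apply \eqref{eq-blocks} to $\nu$ with $J=\{0,\dots,M-1\}$, use \eqref{eq-transfer}, and let $M\to\infty$. The range $p>2$ follows by taking convolution powers, as before.

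Now let $0<p<1$, and let $\Phi_l$ be the Fej\'er kernel, with $\widehat\Phi_l(n)=(1-|n|/l)_+$. The function
\[
f(x)=\frac1M\sum_{j=1}^Me(4^jx)\,\Phi_{4^j/2}(x)
\]
has $\|f\|_{L^1}\le1$ and no negative frequencies. Moreover, $\widehat f(n)\ge1/(2M)$ whenever $|n-4^j|\le4^{j-1}$ for some $1\le j\le M$. The left side of \eqref{eq-Hp} is therefore at least $cM^{1-p}$, while the right side stays bounded. \qed

\subsection{The proof of Theorem \ref{thm-endpoint}}

Let $2^M\le N<2^{M+1}$. The terms with $2^M<n\le N$ contribute at most $1$. Put $a_j=\av{|\widehat\nu|}{2^jU}$ and $b_j=\av{|\widehat\nu|}{2^jV}$. Fix a large absolute integer $l_0$, and let $l_1=\max(l_0,\lceil\log_2M\rceil)$, so that $l_1\le C\log\log N$.

For $l_0\le l\le l_1$, apply Theorem \ref{thm-count} with $r=1$, $\eps=2^{-l}$ and $k=\lfloor\log(1/\eps)\rfloor$. Here $k\le l_1$ and $\eps^{-2/k}\le e^4$. So the numbers $\gamma_j=(a_j-Cl_1^2b_j)_+\le1$ satisfy
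\[
\#\{j:\gamma_j>Cl_1^22^{-l}\}\le C2^ll^{13}.
\]
It follows that
\[
\sum_{j=0}^{M-1}\gamma_j\le C+Cl_1^2\sum_{l=l_0+1}^{l_1}l^{13}+CMl_1^22^{-l_1}\le Cl_1^{16}.
\]
We conclude by \eqref{eq-transfer}. \qed

\subsection{Proof of Corollary \ref{cor}}

(i) Let $f=g+h$ be holomorphic, where $g\in F^p(\D)$ and $h$ is the Poisson integral of $\mu$. Then $\hmu(-n)=-g_{-n}$ for $n\ge1$. Theorem \ref{thm-circle} gives $h\in F^p(\D)$, and hence $f\in F^p(\D)$. The opposite inclusion is trivial.

(ii) Let $\mathcal Y$ be the Banach space of all $f\in C(\T)$ for which the norm
\[
\|f\|_\infty+\Big(\sum_{n\ne0}|n|^{q-1}|\widehat f(n)|^q\Big)^{1/q}
\]
is finite. We must show that $f\mapsto(\widehat f(n))_{n\ge1}$ maps $\mathcal Y$ onto the weighted space $\ell^q(n^{q-1})$, whose dual is $\ell^p(n^{-1})$. It suffices to show that the adjoint is bounded below.

Suppose that $b\in\ell^p(n^{-1})$ and that $f\mapsto\sum_{n\ge1}b_n\widehat f(n)$ has norm at most $1$ on $\mathcal Y$. By the Hahn--Banach theorem, this functional can be written as
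\[
f\mapsto\int_\T f(-x)\,d\mu(x)+\sum_{n\ne0}d_n\widehat f(n),\qquad\|\mu\|\le1,\quad\sum_{n\ne0}\frac{|d_n|^p}{|n|}\le1.
\]
Testing on $e(\pm nx)$ gives $b_n=\hmu(n)+d_n$ and $\hmu(-n)=-d_{-n}$ for $n\ge1$. By Theorem \ref{thm-circle}, $\sum_{n\ge1}|b_n|^p/n\le C_p$, as required. \qed

\begin{thebibliography}{99}

\bibitem{Ar1} D. Ars\'enio, \emph{The trace-free Beurling--Ahlfors transform and the Bourgain--Brezis problem for Hodge systems}, arXiv:2608.04237.

\bibitem{Ar2} D. Ars\'enio, \emph{Bourgain--Brezis selection maps for Hodge systems in Besov and Triebel--Lizorkin spaces}, arXiv:2609.33876.

\bibitem{Bo} J. Bourgain, \emph{On triples in arithmetic progression}, Geom. Funct. Anal. 9 (1999), 968--984.

\bibitem{BB} J. Bourgain and H. Brezis, \emph{On the equation $\operatorname{div}Y=f$ and application to control of phases}, J. Amer. Math. Soc. 16 (2003), 393--426.

\bibitem{CS} E. Croot and O. Sisask, \emph{A probabilistic technique for finding almost-periods of convolutions}, Geom. Funct. Anal. 20 (2010), 1367--1396.

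\bibitem{Dai} X. Dai, W. Deng, Y. Shi, T. Wu and Y. Yang, \emph{Bounded representatives in critical Sobolev--Hodge spaces}, arXiv:2608.07845.

\bibitem{DRW} F. Da Lio, T. Rivi\`ere and J. Wettstein, \emph{Bergman--Bourgain--Brezis-type inequality}, J. Funct. Anal. 281 (2021), 109201.

\bibitem{HQW} Y. Han, Y. Qiu and Z. Wang, \emph{Da Lio--Rivi\`ere--Wettstein-type inequality for weighted Bergman spaces}, arXiv preprint, 2021.

\bibitem{HJ} V. Havin and B. J\"oricke, \emph{The Uncertainty Principle in Harmonic Analysis}, Springer, 1994.

\bibitem{Kl} I. Klemes, \emph{A note on Hardy's inequality}, Canad. Math. Bull. 36 (1993), 442--448.

\bibitem{MS} N. S. Mande and S. Sanyal, \emph{On parity decision trees for Fourier-sparse Boolean functions}, Proceedings of FSTTCS, 2020.

\bibitem{MPS} O. C. McGehee, L. Pigno and B. Smith, \emph{Hardy's inequality and the $L^1$ norm of exponential sums}, Ann. of Math. 113 (1981), 613--618.

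\bibitem{Ru} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. 9 (1960), 203--227.

\bibitem{Sa1} M. Sababheh, \emph{Two-sided probabilistic versions of Hardy's inequality}, J. Fourier Anal. Appl. 13 (2007), 577--587.

\bibitem{Sa2} M. Sababheh, \emph{Hardy-type inequalities on the real line}, J. Inequal. Pure Appl. Math. 9 (2008).

\bibitem{San} S. Sanyal, \emph{Fourier sparsity and dimension}, Theory Comput. 15 (2019).

\end{thebibliography}

\end{document}
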